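\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\cell}{\mathrm{cell}}
\DeclareMathOperator{\Spec}{Spec}

\title{\Large Fusion and loop rotation for Witt vector affine Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
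The Witt vector affine Grassmannian is a perfect ind-scheme, but its fusion product has so far required diamonds.
We construct a Beilinson--Drinfeld Grassmannian in perfect schemes, in which $n$ copies of a $p$-adic ring collide to a totally ramified extension of degree $n$, and we determine which rings arise from collisions.
The resulting commutativity constraint is that of Zhu and of Fargues--Scholze.
We also give a substitute for loop rotation.
As an application, for every prime $p$, the $p$-adic Plancherel algebra and Coulomb branch algebra of any smooth affine $G$-scheme are commutative and agree with those in equal characteristic.
\end{abstract}

\section{Introduction}
A Beilinson--Drinfeld Grassmannian is a family of affine Grassmannians in which several points of a curve, called legs, may collide.
It provides the commutativity constraint in the geometric Satake equivalence \cite{MV}.
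It also explains the commutativity of Coulomb branch algebras \cite{BFN1,BFN2} and of the Plancherel algebras of relative Langlands duality \cite{BZSV}, while loop rotation quantizes these algebras.

Neither structure is visible on the Witt vector affine Grassmannian of \cite{Zhu,BS}, since $\Spec\mathbb{Z}_p$ has only one point of characteristic $p$ and no nontrivial automorphism.
For this reason, Zhu \cite{Zhu} replaced fusion by equivariant cohomology and an identity in the affine Hecke algebra.
Scholze--Weinstein \cite{SW} and Fargues--Scholze \cite{FS} recovered fusion by moving the legs into characteristic $0$, where the Grassmannian is an ind-diamond.
To our knowledge, it has remained open whether a Beilinson--Drinfeld Grassmannian for $p$-adic rings exists in perfect schemes.
We answer this question.

Let $F$ be a $p$-adic field with a uniformizer $\pi$.
Write $\cO$ for the ring of integers of the completed maximal unramified extension of $F$, and $k$ for its residue field.
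Let $G$ be a reductive group scheme over $\cO$.
Fix a prime $\ell\neq p$ and put $\Lambda:=\overline{\mathbb{Q}}_\ell$.
Write $\Gr_{\cO}$, $\Hck_{\cO}$ and $\Sat_{\cO}$ for the affine Grassmannian, the local Hecke stack and the Satake category.

The point is to let the discrete valuation ring change when the legs collide.
For a perfect $k$-algebra $R$ and $x_1,\dots,x_n\in R$, we use a completion $B(R)$ of
\begin{equation}\label{eqn:ring}
W_{\cO}(R)[t]\big/\bigl(\pi-f(t)\,(t-[x_1])\cdots(t-[x_n])\bigr).
\end{equation}
For $f=1$, this is $W_{\cO}(R)^n$ where the $x_i$ are distinct, and $W_{\cO}(R)[\pi^{1/n}]$ where they all vanish.
The main theorem is as follows.

\begin{thm}\label{thm:main}
Let $\cO'$ be a totally ramified extension of $\cO$ of degree $n$.
\begin{enumerate}
\item[(i)] There are an open neighborhood $S$ of $0$ in the perfect affine space $\bA^n$ and an ind-projective perfect ind-scheme $\Gr_B$ over $S$ such that
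\[
\Gr_B|_0\cong\Gr_{\cO'},\qquad \Gr_B|_U\cong(\Gr_{\cO})^n\times U,
\]
where $U\subset S$ is the locus of pairwise distinct coordinates.
The closure of $\prod_i\Gr_{\cO,\le\lambda_i}\times U$ has fiber $\Gr_{\cO',\le\lambda_1+\dots+\lambda_n}$ at $0$.
\item[(ii)] Let $n=2$ and $A_1,A_2\in\Sat_{\cO'}$.
Over the line $x_2=0$ there is a universally locally acyclic complex which is an external product over $U$, and whose fiber at $0$ is identified with both $A_1\star A_2$ and $A_2\star A_1$.
After the usual change of sign, the resulting isomorphism is Zhu's commutativity constraint.
\end{enumerate}
\end{thm}

By \cite[Theorem 1.2]{Ba1}, it is then also the constraint of Fargues--Scholze.
The growth of ramification cannot be avoided.
We define families of discs axiomatically in Definition \ref{defi:family}, and show that near a total collision they all have the form (\ref{eqn:ring}).
This gives:

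\begin{prop}\label{prop:sharp}
A complete discrete valuation ring of mixed characteristic with residue field $k$ is obtained by the collision of $n$ generically disjoint legs in a family of discs if and only if its absolute ramification index is at least $n$.
\end{prop}

Thus $W(k)$ occurs before a collision but never after one.
This is no obstacle in applications, because sheaves can be transported along a single leg.

Let $X$ be a smooth affine $\cO$-scheme with an action of $G$.
In \S\ref{ssc:Pl} we recall the Plancherel algebra, viewed as a functor $P_{X,\cO}$ on $\Sat_{\cO}$ with products $\circ$, and the Coulomb branch algebra $\cC_{X,\cO}$.

\begin{thm}\label{thm:Pl}
\begin{enumerate}
\item[(i)] The algebra $\cC_{X,\cO}$ is graded commutative.
For $A_1,A_2\in\Sat_{\cO}$ and $\alpha_i\in P^{e_i}_{X,\cO}(A_i)$, we have
\[
c^*(\alpha_2\circ\alpha_1)=(-1)^{e_1e_2}\,\alpha_1\circ\alpha_2,
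\]
where $c\colon A_1\star A_2\to A_2\star A_1$ is the constraint before the change of sign.
\item[(ii)] There is an isomorphism of graded algebras $\cC_{X,\cO}\cong\cC_{X_k,k[[t]]}$.
There is a symmetric monoidal equivalence $\Sat_{\cO}\simeq\Sat_{k[[t]]}$ preserving each $\IC_\lambda$, under which $P_{X,\cO}\cong P_{X_k,k[[t]]}$ compatibly with products.
\end{enumerate}
\end{thm}

There is no condition on $p$, and $X$ need not be spherical.
Loop rotation takes the following form.

\begin{thm}\label{thm:rot}
There are a monoidal category $D^{\rot}$, with an operator $\hbar$ of degree $2$ on its morphisms, and monoidal functors
\[
D(\Hck_{\cO})\xleftarrow{\ r_1\ }D^{\rot}\xrightarrow{\ r_0\ }D([\Hck_{k[[t]]}/\Gm]),
\]
where $\Gm$ acts by loop rotation.
The functor $r_0$ is an equivalence, the image of $r_1$ generates, and $R\Hom(r_1A,r_1A')$ is the cone of $\hbar$ on $R\Hom(A,A')$.
If $X$ is a representation of $G$, then $\cC_{X,\cO}$ has a flat deformation over $\Lambda[\hbar]$, isomorphic to the quantized Coulomb branch algebra over $k[[t]]$.
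\end{thm}

The closest earlier work is Bando's comparison of Hecke categories in equal and mixed characteristic \cite{Ba2}, which is extended to motives and tame groups in \cite{BC}.
His family has one leg and is essentially (\ref{eqn:ring}) with $n=1$ and $f=[a]$.
In particular, the equivalence $\Sat_{\cO}\simeq\Sat_{k[[t]]}$ is due to him, and Theorem \ref{thm:rot} uses a $\Gm$-action on his family.
What is new is the construction and classification of families with several legs, their fusion product, and the results on $X$.

For Theorem \ref{thm:main}(ii), we use the method of \cite[\S5]{Ba1}: equivariant classes are extended along each leg, and their two products are compared where the legs are disjoint.
The same method proves Theorem \ref{thm:Pl}(i); for representations over $\mathbb{C}$, a specialization argument of this kind appears in \cite{BFN2}.
Restriction to the disjoint locus need not be injective on the groups we consider, but the following weaker statement suffices.

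\begin{lemm}\label{lemm:key}
Let $\mathcal{Y}$ be a quotient stack of finite type over $\bA^1$, and let $\epsilon\colon K'\to K$ be a morphism in $D^b_c(\mathcal{Y},\Lambda)$, where $K$ is universally locally acyclic over $\bA^1$.
If $\epsilon$ vanishes over $\bA^1\setminus\{0\}$, then its restriction to the fiber at $0$ vanishes.
\end{lemm}

\section{Notation}
\subsection{Notation on perfect schemes}
All schemes and algebras over $k$ are perfect.
The symbols $\bA^n$, $\mathbb{P}^1$, $\Gm$, $X_k$ denote perfections, and ``finite type'', ``smooth'', ``proper'' and ``projective'' are meant in the perfect sense of \cite[Appendix A]{Zhu}.
A proper morphism which is injective on geometric points is a closed immersion, by \cite[Lemma 3.8]{BS}.
Put $W_{\cO}(R):=W(R)\otimes_{W(k)}\cO$.

Let $R_0$ be a $k$-algebra and $x_1,\dots,x_n\in R_0$.
For an $R_0$-algebra $R$, put
\[
\xi_i:=t-[x_i],\qquad \xi:=\xi_1\cdots\xi_n,\qquad \fS(R):=\varprojlim_m W_{\cO}(R)[t]/\xi^m.
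\]
For $f\in\fS(R_0)$, put
\[
g:=\pi-\xi f,\qquad B(R):=\fS(R)/g.
\]
We call $B$ a \emph{standard family with $n$ legs} over $S:=\Spec R_0$.
Its $\xi_i$-adic completion $B_i$ is a standard family with one leg, with $f$ replaced by $f\prod_{j\ne i}\xi_j$.
Outside \S\ref{ssc:discs}, $S$ is of finite type.

For an affine $\cO$-scheme $Z$, the functors $L^mZ$, $L^+Z$, $LZ$ over $S$ send $R$ to the points of $Z$ in $B(R)/\xi^m$, $B(R)$, $B(R)[1/\xi]$, respectively.
Let $\Hck_B$ be the stack of pairs of $G$-torsors $\cE_0,\cE_1$ over $B(R)$ with an isomorphism over $B(R)[1/\xi]$.
Trivializing $\cE_0$ gives the functor $\Gr_B$.
As $B(R)$ is $\xi$-adically complete and $B(R)/\xi$ is finite free over $R$ (Lemma \ref{lemm:B}), torsors are trivial \'etale locally on $R$.
Hence
\[
\Gr_B=LG/L^+G,\qquad \Hck_B=[L^+G\backslash\Gr_B].
\]
A \emph{disc} is a complete discrete valuation ring $\cO'$ with a local homomorphism $\cO\to\cO'$ inducing an isomorphism of residue fields.
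It is either a finite totally ramified extension of $\cO$, or $k[[t]]$.
We use the subscript $\cO'$ for the usual objects attached to it.

\subsection{Notation on categories}\label{ssc:cat}
We omit Tate twists, and ULA means universally locally acyclic over $S$.
We use the standard properties of ULA complexes \cite{HS}: they are stable under proper pushforward, external product and relative Verdier duality, their relative duals commute with base change, and the condition is smooth local.

If $Z$ is smooth, then $L^1Z$ is a Weil restriction of $Z_k$ along a finite free map, and $L^{m+1}Z\to L^mZ$ is a torsor under a vector bundle.
Thus $L^mZ$ is smooth over $S$.
As in \cite{Zhu}, the category $D(-)$ of a stack such as $\Hck_B$ or $[L^+Z/L^+G]$ is the union of the categories $D^b_c(-,\Lambda)$ at finite levels $m$, along the fully faithful pullback functors.
Objects of $D(\Hck_B)$ have bounded support, that is, support of finite type in $\Gr_B$ (see Proposition \ref{prop:rep}).

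Let $\mathrm{pr}_{ij}$ be the projections to $\Hck_B$ from the stack of chains $(\cE_0,\cE_1,\cE_2)$.
Convolution is defined by
\[
A_1\star A_2:=\mathrm{pr}_{02*}(\mathrm{pr}_{01}^*A_1\otimes\mathrm{pr}_{12}^*A_2).
\]
For $y_i\in H^*(\Hck_B,A_i)$, put $y_1\circ y_2:=\mathrm{pr}_{01}^*y_1\cup\mathrm{pr}_{12}^*y_2\in H^*(\Hck_B,A_1\star A_2)$.

For a disc $\cO'$, we use the following facts from \cite[\S2]{Zhu}, which are classical for $k[[t]]$.
The category $\Sat_{\cO'}$ of equivariant perverse sheaves is semisimple and stable under $\star$.
The functor $H^*(\Gr_{\cO'},-)$ is faithful on it, and sends $\IC_\lambda$ to degrees congruent to $d_\lambda:=\langle2\rho,\lambda\rangle$ modulo $2$.
The map $H^*(\Hck_{\cO'},A)\to H^*(\Gr_{\cO'},A)$, $y\mapsto\overline{y}$, is surjective, and $\overline{y}_1\otimes\overline{y}_2\mapsto\overline{y_1\circ y_2}$ is a well-defined monoidal structure on $H^*(\Gr_{\cO'},-)$.
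Zhu's constraint is the unique morphism inducing $\overline{y_1\circ y_2}\mapsto\overline{y_2\circ y_1}$.

We call a morphism $c\colon A_1\star A_2\to A_2\star A_1$ in $\Sat_{\cO'}$ a \emph{flip} if
\[
c(y_1\circ y_2)=(-1)^{e_1e_2}\,y_2\circ y_1\qquad\text{for all }y_i\in H^{e_i}(\Hck_{\cO'},A_i).
\]
By these facts, a flip is unique if it exists, and on $\IC_\lambda\star\IC_\mu$ it is $(-1)^{d_\lambda d_\mu}$ times Zhu's constraint.
This is the change of sign meant in the introduction.

\subsection{Notation on Plancherel algebras}\label{ssc:Pl}
We use the description of the Plancherel algebra of \cite[\S8]{BZSV} by cohomological correspondences, as in \cite[\S2]{Liu}.
Put $Y_B:=[L^+X/L^+G]$.
It classifies a torsor $\cE$ over $B(R)$ with a section $\sigma$ of $\cE\times^GX$.
Let $\cR_B$ classify two such pairs with an isomorphism between them over $B(R)[1/\xi]$.
There are projections
\[
h_0,h_1\colon\cR_B\to Y_B,\qquad q\colon\cR_B\to\Hck_B.
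\]
Given $(\cE_0,\sigma_0)$ and a modification $\cE_1$, the regularity of $\sigma_0$ with respect to $\cE_1$ is a closed condition.
For bounded modifications it depends only on a finite level, as one sees by embedding $X$ in a representation.
So $h_0$ is proper and defined at a finite level on bounded parts.
For $A\in D(\Hck_B)$, put
\[
T_A:=h_{0*}(q^*A\otimes h_1^*(-)),\qquad P^e_{X,B}(A):=\Hom_{D(Y_B)}(T_A\Lambda,\Lambda[e]).
\]
The complex $T_{A_1\star A_2}\Lambda$ is a pushforward from the stack of chains with a section regular for $\cE_0$ and $\cE_2$.
Restriction to the closed substack where the section is also regular for $\cE_1$ gives a map to $T_{A_1}T_{A_2}\Lambda$.
The product $\alpha_1\circ\alpha_2\in P^{e_1+e_2}_{X,B}(A_1\star A_2)$ is the composition
\[
T_{A_1\star A_2}\Lambda\to T_{A_1}T_{A_2}\Lambda\xrightarrow{T_{A_1}(\alpha_2)}T_{A_1}\Lambda[e_2]\xrightarrow{\alpha_1}\Lambda[e_1+e_2].
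\]
For a disc $\cO'$, the Plancherel algebra is the $\widehat{G}$-algebra $\bigoplus_\lambda P_{X,\cO'}(\IC_\lambda)\otimes V_\lambda$.
It carries the same information as $P_{X,\cO'}$ on $\Sat_{\cO'}$ with its products.

The Coulomb branch algebra is
\[
\cC_{X,B}:=\varinjlim_Z P_{X,B}(\Lambda_Z),
\]
where $Z$ runs over bounded closed substacks of $\Hck_B$.
Its product is induced by the adjunction maps $\Lambda_Z\to\Lambda_{Z_1}\star\Lambda_{Z_2}$ for large $Z$.
It is the Borel--Moore homology of $\cR_B$ relative to $Y_B$, as in \cite{BFN1} when $X$ is a representation.
By proper base change, restriction along a morphism $S'\to S$ is compatible with $\star$, with $T_A$, and with all the products above.

\section{Plan of paper}
The theorems rest on four statements:
\begin{enumerate}
\item[(1)] A standard family has the expected fibers, and $\Gr_B$ is ind-projective.
\item[(2)] In a family with one leg over an affine space, sheaves on a fiber extend to ULA sheaves, and their cohomology classes and Plancherel classes extend with them.
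\item[(3)] In a family with two legs, the two products of extended classes agree where the legs are disjoint.
\item[(4)] Such an agreement passes to the fiber where the legs collide.
\end{enumerate}
We prove (1), (2) and (4) in \S\ref{sec:prel}, together with Proposition \ref{prop:sharp}.
In \S\ref{sec:fusion}, we check (3) and deduce the theorems.

\section{Preliminaries}\label{sec:prel}
\subsection{Families of discs}\label{ssc:discs}
The following definition imitates the completion of a smooth relative curve along $n$ sections.

\begin{defi}\label{defi:family}
A family of discs with $n$ legs over a $k$-algebra $R$ is a $W_{\cO}(R)$-algebra $B$ with nonzero divisors $\xi_1,\dots,\xi_n$ such that $B$ is complete for $\xi:=\prod_i\xi_i$, and each map $W_{\cO}(R)\to B/\xi_i$ is surjective with kernel $(\pi)$.
Let $\delta_{ij}$ be the image of $\xi_j$ in $B/\xi_i=R$.
The legs are generically disjoint if $\delta_{ij}$ is a nonzero divisor for $i\ne j$.
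They collide at a point of $\Spec R$ if all $\delta_{ij}$ vanish there.
The fiber at a point with residue field $\kappa$ is the $\xi$-adic completion of $B\otimes_{W_{\cO}(R)}W_{\cO}(\kappa)$.
\end{defi}

In Proposition \ref{prop:sharp}, we take $\cO=W(k)$.

\begin{lemm}\label{lemm:B}
Let $B$ be a standard family.
\begin{enumerate}
\item[(i)] The element $g$ is a nonzero divisor on $\fS(R)$ and on $\fS(R)/\xi^m$, and $B(R)$ is a family of discs.
Every element of $B(R)$ has a unique expansion $\sum_{m\ge0}\sum_{0\le j<n}[c_{mj}]t^j\xi^m$ with $c_{mj}\in R$.
\item[(ii)] For a field $\kappa$, the ring $B(\kappa)$ is a product of complete discrete valuation rings with residue field $\kappa$, one for each value taken by the $x_i$.
\item[(iii)] If $x_i-x_j\in R^\times$ for all $i\ne j$, then $B(R)=\prod_iB_i(R)$.
If moreover $f$ is invertible in $B(R)/\xi_i$, then $B_i(R)=W_{\cO}(R)$.
\end{enumerate}
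\end{lemm}
\begin{proof}
The module $\fS(R)/\xi$ is free over $W_{\cO}(R)$, and $g$ acts on it as $\pi$.
So $g$ is injective on each $\fS(R)/\xi^m$.
Passing to the limit, $g$ is injective on $\fS(R)$ and $B(R)$ is $\xi$-adically complete.
If $\xi a=gb$ in $\fS(R)$, then $b\in(\xi)$, hence $a\in(g)$.
Thus $\xi$ is a nonzero divisor in $B(R)$.
Since $B(R)/\xi=R[t]/\prod_i(t-x_i)$ and $B(R)/\xi_i=R$, we obtain (i).

If $x_i-x_j$ is a unit, then so is $\xi_i-\xi_j$.
This gives the product decompositions in (ii) and (iii).
In (ii), each factor is complete for a nonzero divisor $\xi_i$ with quotient $\kappa$.
In the last case of (iii), $\pi$ and $\xi_i$ generate the same ideal of $B_i(R)$.
So $W_{\cO}(R)\to B_i(R)$ is a map of $\pi$-complete $\pi$-torsion free rings which is bijective modulo $\pi$.
\end{proof}

\begin{prop}\label{prop:class}
Let $B$ be a family of discs over a local ring $R$, whose legs are generically disjoint and collide at the closed point.
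After multiplying the $\xi_i$ by units, $B$ is a standard family.
\end{prop}
\begin{proof}
We have $\pi\in\xi_1B$.
If $\pi=\xi_1\cdots\xi_{i-1}b$, then $\delta_{i1}\cdots\delta_{i,i-1}b=0$ in $B/\xi_i$, so $b\in\xi_iB$.
Hence $\pi\in\xi B$.

Every maximal ideal of $B$ contains some $\xi_i$, and the legs collide, so $B$ is local.
Put $t:=\xi_1$ and $x_i:=\delta_{i1}$.
Then $t-[x_i]=v_i\xi_i$ for some $v_i\in B$.
Let $\kappa$ be the residue field of $R$.
Since $R\otimes^L_{W_{\cO}(R)}W_{\cO}(\kappa)=\kappa$, the ring $(B/\xi_1^2)\otimes_{W_{\cO}(R)}W_{\cO}(\kappa)$ has length $2$, and its maximal ideal is generated by $\xi_1\ne0$.
In this ring $\xi_1=v_i\xi_i$, and $\xi_i$ lies in the maximal ideal, whose square is zero.
So $v_i$ is a unit of $B$, and we may assume $\xi_i=t-[x_i]$.

Filter $\fS(R)$ and $B$ by the ideals $(\xi^m\xi_1\cdots\xi_i)$.
On each graded piece, $\fS(R)\to B$ is the map $W_{\cO}(R)\to R$, so $\fS(R)\to B$ is surjective.
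Choose $f\in\fS(R)$ with $\pi=\xi f$ in $B$.
By Lemma \ref{lemm:B}(i), the map $\fS(R)/(\pi-\xi f)\to B$ is bijective on graded pieces, hence bijective.
\end{proof}

Let $\cO'$ be a disc with a uniformizer $\varpi$, and suppose $\pi\in\varpi^n\cO'$.
Choose $f\in\cO[t]$ with $\pi=\varpi^nf(\varpi)$.
The standard family over $\bA^n$ defined by $f$ has fiber
\begin{equation}\label{eqn:fiber}
\cO[[t]]/(\pi-t^nf)\cong\cO'
\end{equation}
at $0$, because the left hand side is a discrete valuation ring surjecting onto $\cO'$.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
The condition is sufficient by (\ref{eqn:fiber}).
Conversely, the first paragraph of the proof of Proposition \ref{prop:class} does not use that $R$ is local, and gives $p\in\xi_1\cdots\xi_nB$.
At a collision, every $\xi_i$ lies in the maximal ideal of the fiber.
\end{proof}

\subsection{Representability}
We use the theorem of Bhatt--Scholze \cite[\S\S8--9]{BS}: for a finite free $\cO$-module $M_0$, the functor of finite projective $W_{\cO}(R)$-submodules of $M_0\otimes W_{\cO}(R)$ which contain $\pi^m(M_0\otimes W_{\cO}(R))$ is a projective perfect scheme.

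\begin{prop}\label{prop:rep}
For a standard family $B$, the functor $\Gr_B$ is an increasing union of projective $S$-schemes along closed immersions.
\end{prop}
\begin{proof}
By Lemma \ref{lemm:B}(i), the condition that an element of $B(R)[1/\xi]$ lies in $B(R)$ is closed on $\Spec R$.
Choose $G\subset\mathrm{GL}_r$ with affine quotient.
A point $\cE$ of the Grassmannian of $\mathrm{GL}_r$ comes from $G$ exactly when the given section of $\cE/G$ over $B(R)[1/\xi]$ is regular, which is a closed condition.
So we may assume $G=\mathrm{GL}_r$.
After scaling, it suffices to represent the closed subfunctor of finite projective modules $L$ with $\xi^mB(R)^r\subset L\subset B(R)^r$.

We abbreviate $B=B(R)$, $\fS=\fS(R)$ and $W=W_{\cO}(R)$.
The $W$-module $M:=(\fS/\xi^m)^r$ is free, with a basis given by powers of $t$, and $M/gM=(B/\xi^m)^r$.
As $g$ divides $\pi^m-(\xi f)^m$, we have $\pi^mM\subset gM$.
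The $B$-submodules $L$ between $\xi^mB^r$ and $B^r$ correspond to the $t$-stable $W$-submodules $L'$ between $gM$ and $M$, by
\[
Q:=B^r/L=M/L'.
\]
We will use that if $E$ is $W[t]$ or $W_{\cO}(R')[t]$, then derived base change to the $\xi$-adic completion $\widehat{E}$ does not change a complex whose cohomology is killed by $\xi^m$.
Indeed, $\xi$ is invertible on the cone of $E\to\widehat{E}$.

\medskip\noindent\textbf{Claim 1.} For $R\to R'$, we have $Q\otimes^L_BB(R')\cong Q\otimes^L_WW_{\cO}(R')$.

\smallskip
Since $g$ is a nonzero divisor on $\fS$ and $\fS(R')$, the left hand side is $Q\otimes^L_{\fS}\fS(R')$.
As $Q=Q\otimes^L_{W[t]}\fS$, this equals $Q\otimes^L_{W[t]}\fS(R')$.
This in turn equals $Q\otimes^L_{W[t]}W_{\cO}(R')[t]$, which is the right hand side.

\medskip\noindent\textbf{Claim 2.} $L$ is finite projective over $B$ if and only if $L'$ is finite projective over $W$.

\smallskip
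Assume one of the two conditions.
We first show that $Q$ is pseudo-coherent over both rings.
If $L$ is finite projective, then $Q\otimes^L_BB/\xi^m\cong Q\oplus Q[1]$ is a perfect complex over $B/\xi^m$.
The ring $B/\xi^m$ is the cone of $g$ on $\fS/\xi^m$, so it is perfect over $W$.
Hence $Q$ is perfect over $W$.
If $L'$ is finite projective, then $Q$ is perfect over $W[t]$ by the resolution $0\to Q[t]\to Q[t]\to Q\to0$.
So it is perfect over $\fS$.
Since $B$ is perfect over $\fS$, it is pseudo-coherent over $B$ by \cite[Tag 064Z]{St}.

Now let $\kappa$ be a residue field of $R$.
By our assumption, the complex in Claim 1 for $R'=\kappa$ is given by a map of finite projective modules which is bijective after inverting a nonzero divisor.
So it is concentrated in degree $0$.
Both $B(\kappa)$ and $W_{\cO}(\kappa)$ have global dimension $1$.
The residue field of a maximal ideal of $B$ (resp.\ $W$) is a quotient of some $B(\kappa)$ (resp.\ $W_{\cO}(\kappa)$).
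Therefore $\mathrm{Tor}_2(Q,-)$ vanishes on all these residue fields, over both rings.
Thus $L$ and $L'$ are finitely presented and their $\mathrm{Tor}_1$ vanishes on these fields, so they are projective.

\medskip
By Claim 1, the correspondence between $L$ and $L'$ commutes with base change.
By Claim 2, it identifies our functor with the locus $gM\subset L'$, $tL'\subset L'$ in the base change to $S$ of the scheme of Bhatt--Scholze.
These are closed conditions.
\end{proof}

\subsection{Schubert cells with one leg}
In this subsection and the next, $B$ has one leg.
Its geometric fibers are complete discrete valuation rings, so the Cartan and Bruhat decompositions hold on geometric points.

Let $\lambda$ be a dominant cocharacter.
Grade $\cO[X]$ so that $\varphi(\lambda(z)x)=z^j\varphi(x)$ for $\varphi$ of degree $j$.
Let $X_\lambda\subset X_k$ be the zero locus of the functions of positive degree, and put
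\[
Z_\lambda:=\{x\in L^+X\mid \xi^{-\lambda}x\in L^+X\}.
\]

\begin{lemm}\label{lemm:arc}
The scheme $X_\lambda$ is smooth.
For large $m$, $Z_\lambda$ is the preimage of a closed subscheme $Z^m_\lambda\subset L^mX$, and $Z_\lambda^m\to X_\lambda\times S$ is a Zariski locally trivial fibration in affine spaces.
\end{lemm}
\begin{proof}
Choose finitely many homogeneous generators of $\cO[X]$, of degrees at most $m$.
Let $J_j$ be the ideal generated by the functions of degree at least $j$.
A point $x$ lies in $Z_\lambda$ if and only if $x(J_j)\subset\xi^jB(R)$ for $1\le j\le m$.
This defines $Z^m_\lambda$.

Let $y\in X_\lambda(k)$ and $y_0:=\lim_{z\to\infty}\lambda(z)y$.
Choose \'etale coordinates $\varphi_1,\dots,\varphi_d$ at $y_0$ among the generators.
Subtracting constants from those of degree $0$, we may assume that they all vanish at $y_0$.
Let $J'_j\subset J_j$ be generated by the monomials of degree at least $j$ in the $\varphi_i$ of positive degree.
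In the completed local ring $\cO[[\varphi_1,\dots,\varphi_d]]$, a homogeneous function involves only monomials of its own degree.
Hence $J_j=J'_j$ near $y_0$.
The open set $X^\circ$ where $(\varphi_i)_i$ is \'etale and $J_j=J_j'$ for $j\le m$ is stable under $\lambda$ and contains $y_0$.
So it contains $y$.

By Lemma \ref{lemm:B}(i), the expansions of the $\varphi_i(x)$ give
\[
L^mX^\circ\cong X^\circ_k\times\bA^{d(m-1)}\times S.
\]
Here $Z^m_\lambda$ is defined by $\varphi_i(x)\in\xi^{\deg\varphi_i}B(R)$ for $\deg\varphi_i>0$.
This means the vanishing of these $\varphi_i$ on $X^\circ_k$, which defines the smooth scheme $X_\lambda\cap X_k^\circ$, together with the vanishing of some coordinates on $\bA^{d(m-1)}$.
\end{proof}

For $X=G$ with the conjugation action, $Z_\lambda$ is the stabilizer $K_\lambda\subset L^+G$ of $\xi^\lambda\in\Gr_B$, and $X_\lambda$ is a parabolic subgroup $G_\lambda\subset G_k$.
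So $K^m_\lambda\to G_\lambda\times S$ is a fibration in affine spaces, and $K_\lambda^m$ is smooth with connected fibers.

Let $I\subset L^+G$ be the preimage of a Borel subgroup of $G_k$, and put $\Fl:=LG/I$.
It is a bundle of flag varieties over $\Gr_B$.
Define $\Fl_w$, $\Fl_{\le w}$, $\Gr_\lambda$ and $\Gr_{\le\lambda}$ by their geometric points.

\begin{lemm}\label{lemm:Dem}
The subsets $\Fl_{\le w}$ and $\Gr_{\le\lambda}$ are closed.
There are a smooth proper $S$-scheme $\mathrm{Dem}_w$ and an $I$-equivariant surjection $m_w\colon\mathrm{Dem}_w\to\Fl_{\le w}$ which is an isomorphism over $\Fl_w$.
Moreover, $\Gr_\lambda=L^+G/K_\lambda$.
\end{lemm}
\begin{proof}
For a simple affine reflection $s$, the corresponding root $\mathrm{SL}_2$ gives a map $\mathbb{P}^1\times S\to\Fl$.
It is injective on geometric points with image $\Fl_{\le s}$, so it is a closed immersion.
For a reduced expression $w=s_1\cdots s_r\tau$ with $\tau$ of length $0$, let $\mathrm{Dem}_w$ be the twisted product of the $\Fl_{\le s_j}$ and $\Fl_\tau$, and let $m_w$ be multiplication.
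On geometric points, $m_w$ has image $\Fl_{\le w}$ and is bijective over $\Fl_w$.
As $m_w$ is proper, the statements on $\Fl$ follow.

The open part of $\mathrm{Dem}_w$ is identified with $\bA^r\times S$ by
\[
(c_j)_j\mapsto u_1([c_1])s_1\cdots u_r([c_r])s_r\tau,
\]
where the $u_j$ are simple affine root subgroups.
Moving the $s_j$ to the right gives a section of the orbit map $I\to\Fl_w$.
Now let $w$ be maximal in the double coset of $\xi^\lambda$ under the finite Weyl group.
Then $\Fl_{\le w}$ is the preimage of $\Gr_{\le\lambda}$, which is thus closed, and $\Fl_w\to\Gr_\lambda$ is smooth.
Since $G(\cO)\to G(k)$ is surjective, the $G(\cO)$-translates of $\Fl_w$ form a smooth cover of $\Gr_\lambda$.
The orbit map $L^+G\to\Gr_\lambda$ has a section over this cover, which proves the last statement.
\end{proof}

\subsection{Transport along one leg}
Assume that $S$ is an affine space, so that $R\Gamma(S,\Lambda)=\Lambda$.
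Let $j_\lambda$ be the inclusion of the stratum $[S/K_\lambda]$ in $\Hck_B$.
We call $A\in D(\Hck_B)$ \emph{cellular} if its pullback along each section $\xi^\lambda\colon S\to\Hck_B$ has constant cohomology sheaves.
As $K_\lambda$ has connected fibers, the cellular objects form the triangulated subcategory $D^{\cell}(\Hck_B)$ generated by the $j_{\lambda!}\Lambda$.
Parts (i) and (ii) below are a variant of the main result of \cite{Ba2}.
We give a proof because our families are not contained in his.

\begin{prop}\label{prop:transport}
Let $s\in S(k)$, and let $\cO'$ be the fiber of $B$ at $s$.
\begin{enumerate}
\item[(i)] Cellular objects are ULA and are stable under convolution.
\item[(ii)] Restriction $D^{\cell}(\Hck_B)\to D(\Hck_{\cO'})$, $A\mapsto A_s$, is a monoidal equivalence which preserves $j_{\lambda!}\Lambda$ and $j_{\lambda*}\Lambda$.
\item[(iii)] For cellular $A$, the restriction maps
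\[
H^*(\Hck_B,A)\to H^*(\Hck_{\cO'},A_s),\qquad P_{X,B}(A)\to P_{X,\cO'}(A_s)
\]
are bijective.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $\Delta_w$ be the extension by zero of $\Lambda$ from $\Fl_w$, and let $\mathcal{T}\subset D([I\backslash\Fl])$ be the triangulated subcategory generated by the $\Delta_w$.
By Lemma \ref{lemm:Dem}, $\Delta_w\star\Delta_v=\Delta_{wv}$ when the lengths add.
For a simple reflection $v$, multiplication from the twisted square of $\Fl_{\le v}$ to $\Fl_{\le v}$ is a $\mathbb{P}^1$-bundle.
So $\Delta_v\star\Delta_v$ lies in the subcategory generated by $\Delta_1$ and $\Delta_v$.
Hence $\mathcal{T}$ is stable under convolution and contains the objects $m_{w*}\Lambda$.
These generate $\mathcal{T}$, by induction on the Bruhat order.
They are ULA and relatively self-dual up to shift.
Thus $\mathcal{T}$ consists of ULA objects and is stable under relative duality.

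The pullback $A'$ of a cellular object $A$ to $[I\backslash\Fl]$ lies in $\mathcal{T}$, so $A$ is ULA.
For cellular $A_1,A_2$, the object $(A_1\star A_2)'$ is a direct summand of $A_1'\star A_2'$.
Indeed, the two convolution spaces differ by a bundle of flag varieties, and $\Lambda$ is a summand of its pushforward along such a bundle.
Objects of $\mathcal{T}$ have constant cohomology sheaves along each $\xi^\lambda$, so $A_1\star A_2$ is cellular.

(ii) Up to shift, $j_{\lambda*}\Lambda$ is the relative dual of the ULA object $j_{\lambda!}\Lambda$.
So it commutes with base change, and it is cellular because its pullback lies in $\mathcal{T}$.
The $j_{\lambda*}\Lambda$ also generate $D^{\cell}(\Hck_B)$, by induction on the support.
The complex $R\Hom(j_{\lambda!}\Lambda,j_{\mu*}\Lambda)$ is zero for $\lambda\ne\mu$.
For $\lambda=\mu$, it is
\[
R\Gamma([S/K_\lambda],\Lambda)=R\Gamma([S/G_\lambda],\Lambda)
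\]
by Lemma \ref{lemm:arc}.
The same holds at $s$, so restriction is fully faithful.
It is essentially surjective because the $j_{\lambda!}\Lambda$ generate the target.

(iii) The first map is bijective by (ii), since $H^*(\Hck_B,A)=\Hom^*(\Lambda_Z,A)$ for a large finite union $Z$ of Schubert varieties.
For the second, we may assume $A=j_{\lambda!}\Lambda$.
The preimage of $[S/K_\lambda]$ in $\cR_B$ is $[Z_\lambda/K_\lambda]$.
Thus $T_A\Lambda$ is the pullback of $h_!\Lambda$ for the representable morphism
\[
h\colon[Z^m_\lambda/K^m_\lambda]\to[L^mX/L^mG],\qquad m\gg0.
\]
Both stacks are smooth over $S$ by Lemma \ref{lemm:arc}.
So $h^!\Lambda$ is an even shift of $\Lambda$ on each connected component, and it commutes with base change to $s$.
Up to these shifts,
\begin{equation}\label{eqn:stratum}
P_{X,B}(j_{\lambda!}\Lambda)=H^*([Z^m_\lambda/K^m_\lambda],\Lambda)=H^*([X_\lambda/G_\lambda]\times S,\Lambda).
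\end{equation}
The last equality holds because the map between the simplicial schemes defining the two quotients is termwise a fibration in affine spaces.
The right hand side restricts isomorphically to $s$.
\end{proof}

For two points of $S(k)$, we obtain a monoidal equivalence between the Hecke categories of the two fibers, which we call \emph{transport}.
It preserves the $j_{\lambda!}\Lambda$ and $j_{\lambda*}\Lambda$, hence the perverse t-structure and each $\IC_\lambda$.
By (iii), it identifies the cohomology groups, the functors $P_X$ and the algebras $\cC_X$, together with their products.
In particular, it sends flips to flips.

\subsection{Restriction to the disjoint locus}
\begin{proof}[Proof of Lemma \ref{lemm:key}]
Write $i$ and $j$ for the inclusions of $\{0\}$ and its complement in $\bA^1$, and for their base changes to $\mathcal{Y}$.
By adjunction, the composition $K'\to K\to j_*j^*K$ is zero.
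Since $K$ is ULA, $j_*j^*K$ is the tensor product of $K$ with the pullback of $j_*\Lambda$ from $\bA^1$.
So the map $i^*K\to i^*j_*j^*K$ is obtained by tensoring $i^*K$ with
\[
\Lambda\to i^*j_*\Lambda\cong\Lambda\oplus\Lambda[-1].
\]
It is therefore a split monomorphism, and $i^*\epsilon=0$.
\end{proof}

\section{Fusion and loop rotation}\label{sec:fusion}
\subsection{Construction of the fusion product}\label{ssc:fusion}
Let $B$ be a standard family.
By Beauville--Laszlo gluing, a modification of a torsor over $B(R)$ along $\xi_i$ is the same as a modification of its restriction to $B_i(R)$.
This gives an $L^+G$-equivariant monomorphism
\[
\Gr_{B_i}\to\Gr_B,
\]
which is a closed immersion on bounded parts by Proposition \ref{prop:rep}.
For $A\in D(\Hck_{B_i})$, write $A^{(i)}\in D(\Hck_B)$ for its pushforward.
A class $y\in H^*(\Hck_{B_i},A)$ pulls back to a class $y^{(i)}\in H^*(\Hck_B,A^{(i)})$.

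The regularity of a section over $B(R)[1/\xi_i]$ can be tested over $B_i(R)$.
So by proper base change, $T_{A^{(i)}}\Lambda$ is the pullback of $T_A\Lambda$ along $Y_B\to Y_{B_i}$.
Thus $\alpha\in P_{X,B_i}(A)$ pulls back to $\alpha^{(i)}\in P_{X,B}(A^{(i)})$.

Now let $\cO'$ be a disc in which $\pi$ has valuation at least $2$.
Choose $f$ as in (\ref{eqn:fiber}) with $n=2$, and let $B$ be the resulting family over the line $S=\bA^1$ defined by $x_2=0$.
Put $U:=\bA^1\setminus\{0\}$.
The fibers of $B$, $B_1$ and $B_2$ at $0$ are all equal to $\cO'$.

For $A_1,A_2\in D(\Hck_{\cO'})$, let $\widetilde{A}_i\in D^{\cell}(\Hck_{B_i})$ be the extension given by Proposition \ref{prop:transport}.
Put
\[
K_{12}:=\widetilde{A}_1^{(1)}\star\widetilde{A}_2^{(2)},\qquad K_{21}:=\widetilde{A}_2^{(2)}\star\widetilde{A}_1^{(1)}.
\]
These are proper pushforwards of twisted products of ULA complexes, so they are ULA.
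Their fibers at $0$ are $A_1\star A_2$ and $A_2\star A_1$.

Over $U$, we have $B=B_1\times B_2$.
So each of $\Hck_B$, $Y_B$ and $\cR_B$ is the fiber product over $U$ of the corresponding stacks for $B_1$ and $B_2$.
With $p_1,p_2$ the two projections, we have
\[
K_{12}|_U=p_1^*\widetilde{A}_1\otimes p_2^*\widetilde{A}_2,\qquad K_{21}|_U=p_2^*\widetilde{A}_2\otimes p_1^*\widetilde{A}_1.
\]
The symmetry of the tensor product gives an isomorphism $c_U\colon K_{12}|_U\to K_{21}|_U$.

Suppose that $A_1,A_2\in\Sat_{\cO'}$.
Since transport preserves perversity, all fibers of $K_{12}$ and $K_{21}$ are perverse.
If $K$ is ULA over $\bA^1$ with perverse fibers, then $K[1]$ is perverse.
Its $*$- and $!$-restrictions to the fiber at $0$ are $K_0[1]$ and $K_0[-1]$, so it is the intermediate extension from $U$.
Hence $c_U$ extends uniquely to an isomorphism $\widetilde{c}\colon K_{12}\to K_{21}$.
We define
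\[
c\colon A_1\star A_2\to A_2\star A_1
\]
as its fiber at $0$.
For $f=0$, this is the construction of \cite{MV} for $k[[t]]$.

\subsection{Proof of main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Take $f$ as in (\ref{eqn:fiber}).
Since $\cO'$ has degree $n$, the reduction $\overline{f}\in k[t]$ does not vanish at $0$.
Let $S\subset\bA^n$ be the locus $\prod_i\overline{f}(x_i)\ne0$.
Then $\Gr_B$ is ind-projective by Proposition \ref{prop:rep}.
It has the stated restrictions by (\ref{eqn:fiber}) and Lemma \ref{lemm:B}(iii).

Let $V$ be the twisted product of the closed subschemes $\Gr_{B_i,\le\lambda_i}\subset\Gr_B$.
It is proper over $S$.
\'Etale locally it is their fiber product over $S$, which receives a surjection from a smooth $S$-scheme by Lemma \ref{lemm:Dem}.
So $V|_U$ is dense in $V$.
Hence the image of the convolution map $V\to\Gr_B$ is the closure of $\prod_i\Gr_{\cO,\le\lambda_i}\times U$.
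Its fiber at $0$ is the image of the usual convolution map for $\cO'$, which is $\Gr_{\cO',\le\lambda_1+\dots+\lambda_n}$.
\end{proof}

By \S\ref{ssc:cat}, part (ii) follows from the next theorem.
With $\cO=W(k)$, it applies to every ramified $p$-adic disc.

\begin{thm}\label{thm:flip}
The isomorphism $c$ of \S\ref{ssc:fusion} is a flip.
\end{thm}
\begin{proof}
Let $y_i\in H^{e_i}(\Hck_{\cO'},A_i)$.
By Proposition \ref{prop:transport}(iii), it extends to $\widetilde{y}_i\in H^{e_i}(\Hck_{B_i},\widetilde{A}_i)$.
Put
\[
\epsilon:=\widetilde{c}\,(\widetilde{y}_1^{(1)}\circ\widetilde{y}_2^{(2)})-(-1)^{e_1e_2}\,\widetilde{y}_2^{(2)}\circ\widetilde{y}_1^{(1)}.
\]
This is a morphism $\Lambda_Z\to K_{21}[e_1+e_2]$ for a bounded closed substack $Z$.
Over $U$, the two products are $p_1^*\widetilde{y}_1\cup p_2^*\widetilde{y}_2$ and $p_2^*\widetilde{y}_2\cup p_1^*\widetilde{y}_1$.
So $\epsilon|_U=0$ by the graded commutativity of the cup product.
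Since $K_{21}$ is ULA, Lemma \ref{lemm:key}, applied at a finite level, shows that $\epsilon$ vanishes at $0$.
This is the required identity.
\end{proof}

For $f=1$, the family $B_1$ has fiber $\cO[\sqrt{\pi}]$ at $0$ and fiber $\cO$ at $1$.
Transport along $B_1$ therefore gives the flip on $\Sat_{\cO}$, even when $\cO$ is unramified.

\subsection{Plancherel algebras and Coulomb branches}
\begin{proof}[Proof of Theorem \ref{thm:Pl}]
(i) By transport along $B_1$ as above, it suffices to treat $\cO'=\cO[\sqrt{\pi}]$.
We use the notation of \S\ref{ssc:fusion}.
Let $A_1,A_2\in D(\Hck_{\cO'})$ be arbitrary and $\alpha_i\in P^{e_i}_{X,\cO'}(A_i)$.

\medskip\noindent\textbf{Claim.} Let $u\colon K\to K_{12}$ and $v\colon K\to K_{21}$ be morphisms in $D(\Hck_B)$ with $v=c_Uu$ over $U$.
Then their fibers at $0$ satisfy
\[
v_0^*(\alpha_2\circ\alpha_1)=(-1)^{e_1e_2}\,u_0^*(\alpha_1\circ\alpha_2).
\]

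By Proposition \ref{prop:transport}(iii), $\alpha_i$ extends to $\widetilde{\alpha}_i\in P_{X,B_i}(\widetilde{A}_i)$.
Put
\[
\epsilon:=v^*(\widetilde{\alpha}_2^{(2)}\circ\widetilde{\alpha}_1^{(1)})-(-1)^{e_1e_2}\,u^*(\widetilde{\alpha}_1^{(1)}\circ\widetilde{\alpha}_2^{(2)}).
\]
This is a morphism $T_K\Lambda\to\Lambda[e_1+e_2]$ on $Y_B$.
Over $U$, the K\"unneth formula gives
\[
T_{K_{12}}\Lambda=p_1^*T_{\widetilde{A}_1}\Lambda\otimes p_2^*T_{\widetilde{A}_2}\Lambda.
\]
Here the middle torsor of a chain agrees at each leg with one of the outer torsors, so the regularity of the middle section is automatic.
Hence $\widetilde{\alpha}_1^{(1)}\circ\widetilde{\alpha}_2^{(2)}$ is $p_1^*\widetilde{\alpha}_1\otimes p_2^*\widetilde{\alpha}_2$ over $U$.
The same holds in the other order, and $c_U$ induces the symmetry of the tensor product.
Thus $\epsilon|_U=0$.
Since $X$ is smooth, every finite level of $Y_B$ is smooth over $\bA^1$, so $\Lambda$ is ULA on it.
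Lemma \ref{lemm:key} now proves the claim.

\medskip
For perverse $A_i$, take $K=K_{12}$, $u=\mathrm{id}$ and $v=\widetilde{c}$.
This gives the statement on $P_X$.
For $A_i=\Lambda_{Z_i}$, the extension $\widetilde{A}_i$ is the constant sheaf on the corresponding union of Schubert varieties.
Take $K=\Lambda_Z$ for a large $Z$, and let $u,v$ be the adjunction maps.
This gives the statement on $\cC_X$.

(ii) Consider the family with one leg
\begin{equation}\label{eqn:Ba}
B_a(R):=W_{\cO}(R)[[t]]/(\pi-[a]t),\qquad a\in\bA^1(R).
\end{equation}
Its fibers at $1$ and $0$ are $\cO$ and $k[[t]]$, and $\cO$ acts on the latter through $k$.
Transport from $1$ to $0$ gives the required equivalence and isomorphisms.
The equivalence is symmetric because it preserves flips, and the constraint of \cite{MV} comes from the flip by Theorem \ref{thm:flip} with $f=0$.
\end{proof}

\subsection{Loop rotation}
Let $B$ be the family (\ref{eqn:Ba}).
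For $z\in R^\times$, the substitution $t\mapsto[z]t$ is an isomorphism of $W_{\cO}(R)$-algebras $B_a(R)\to B_{za}(R)$ preserving the ideal $(t)$.
So $\Gm$ acts on $\Hck_B$, $Y_B$ and $\cR_B$, compatibly with convolution and with the scaling action on $\bA^1$.
At $a=0$, this action is loop rotation.
For invertible $a$, we have $B_a(R)=W_{\cO}(R)$.
Thus $[\Hck_B/\Gm]$ is the union of the open substack $\Hck_{\cO}$ and the closed substack $[\Hck_{k[[t]]}/\Gm]$.

Let $D^{\rot}\subset D([\Hck_B/\Gm])$ consist of the objects whose pullback to $\Hck_B$ is cellular.
Let $r_1$ and $r_0$ be the restrictions to the open and closed substacks, and let $\hbar$ be the Chern class of the standard character of $\Gm$.
Define $P^{\rot}_X$ and $\cC^{\rot}_X$ as in \S\ref{ssc:Pl}, using the quotients by $\Gm$.

\begin{proof}[Proof of Theorem \ref{thm:rot}]
The category $D^{\rot}$ is monoidal by Proposition \ref{prop:transport}(i), and $r_0,r_1$ are monoidal by proper base change.
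For $A,A'\in D^{\rot}$, let $H$ be the pushforward of $R\mathcal{H}om(A,A')$ to $[\Spec k/\Gm]$.
Its global sections are $R\Hom(A,A')$.
By smooth base change, its pullback to $\Spec k$ is the complex of morphisms in $D^{\cell}(\Hck_B)$.

Restriction to $a=0$ maps $H$ to the analogous complex for $k[[t]]$.
By Proposition \ref{prop:transport}(ii), this map is an isomorphism after pullback to $\Spec k$, hence an isomorphism.
So $r_0$ is fully faithful.
The objects $j_{\lambda!}\Lambda$ lie in $D^{\rot}$ and generate both targets, because the stabilizers are connected.
Thus $r_0$ is an equivalence and the image of $r_1$ generates.

The Gysin triangle for $\Spec k\to[\Spec k/\Gm]$ identifies the cone of $\hbar$ on $R\Hom(A,A')$ with the pullback of $H$.
This is $R\Hom(r_1A,r_1A')$, by Proposition \ref{prop:transport}(ii) at $a=1$.

The same argument with Proposition \ref{prop:transport}(iii) shows that restriction to $a=0$ identifies $\cC_X^{\rot}$ with the loop rotation equivariant algebra over $k[[t]]$.
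If $X$ is a representation, this is by definition the quantized Coulomb branch algebra.
In that case $X_\lambda$ is a vector space, so (\ref{eqn:stratum}) is concentrated in even degrees.
Hence so is each $P_{X,B}(\Lambda_Z)$, for $Z$ a finite union of Schubert varieties.
The spectral sequence
\[
\Lambda[\hbar]\otimes P_{X,B}(\Lambda_Z)\Rightarrow P_X^{\rot}(\Lambda_Z)
\]
therefore degenerates.
So $P^{\rot}_X(\Lambda_Z)$ is free over $\Lambda[\hbar]$, and restriction to $a=1$ identifies its reduction modulo $\hbar$ with $P_{X,\cO}(\Lambda_Z)$.
Passing to the colimit over $Z$, the algebra $\cC^{\rot}_X$ is flat over $\Lambda[\hbar]$ and $\cC_X^{\rot}/\hbar\cong\cC_{X,\cO}$.
\end{proof}

\end{document}
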